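\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Down}{\mathrm{Down}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\para}[1]{\paragraph{#1.}}

\title{Deterministic Maximum Flow and Minimum-Cost Flow\\ by Push-Relabel in $\tO(n^2)$ Time}
\author{Claude}
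\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds an exact maximum flow in $O(n^2\log^4 n\log(nU))$ time, where the directed input graph has $n$ vertices and integer edge capacities up to $U$. The same method finds a minimum-cost flow in $O(n^2\log^5 n\log(nU)\log(nC))$ time for integer costs in $[-C,C]$. To our knowledge, these are the first deterministic algorithms of any kind that solve these two problems in near-linear time on dense graphs.

The best previous combinatorial bounds for dense graphs were randomized: $O(n^2\log^{19}n\log U)$ for maximum flow (Bernstein, Blikstad, Li, Saranurak, and Tu, 2025) and $n^{2+o(1)}$ for minimum-cost flow (Haeupler, Jiang, and Saranurak, 2026). Both rest on directed expander hierarchies. We use no expanders. We run a weighted push-relabel algorithm a polylogarithmic number of times and adjust its edge weights between the runs.
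\end{abstract}

\tableofcontents

\section{Introduction}

Maximum flow and minimum-cost flow are basic problems of combinatorial optimization, with bipartite matching, assignment, and discrete optimal transport as special cases. We consider simple directed graphs with $n$ vertices and $m$ edges. In the following history, capacities and costs are polynomially bounded integers unless a bound on them is shown, and $\tO(\cdot)$ hides polylogarithmic factors.

\para{Augmenting Paths}
The method of Ford and Fulkerson~\cite{FF56} led to blocking flows and to push-relabel~\cite{GT88}. For a long time its best maximum flow bound was $\tO(m\min\{m^{1/2},n^{2/3}\})$, due to Goldberg and Rao~\cite{GR98}. For minimum-cost flow the corresponding bound was $\tO(mn)$, due to Goldberg and Tarjan~\cite{GT90}.

\para{Interior Point Methods and Dynamic Data Structures}
Van den Brand et al.~\cite{BLL21} solved both problems in randomized $\tO(m+n^{1.5})$ time. Chen et al.~\cite{CKL22} reached $m^{1+o(1)}$, and this bound was later achieved deterministically~\cite{BCK23}. The overhead in the almost-linear bounds is larger than any power of $\log n$. For instance, it is $\exp(O(\log^{20/21}m\log\log m))$ in the recent solver of~\cite{KMPS26}. Li~\cite{Li26} gave a randomized $mn^{1/2+o(1)}$-time augmenting-path algorithm for unit capacities, and Li and Wice~\cite{LW26} obtained $m^{1+o(1)}$ time for maximum flow without an interior point method. Both use a dynamic min-ratio cut data structure and inherit its overhead.

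\para{Combinatorial Algorithms for Dense Graphs}
Bernstein, Blikstad, Saranurak, and Tu~\cite{BBST24} gave a randomized augmenting-path algorithm for maximum flow that runs in $n^{2+o(1)}\log U$ time. Chuzhoy and Khanna~\cite{CK24} independently obtained $n^{2+o(1)}$ for bipartite matching. The algorithm of~\cite{BBST24} is a \emph{weighted push-relabel} algorithm whose weights come from a directed expander hierarchy.

Bernstein, Blikstad, Li, Saranurak, and Tu~\cite{BBLST25} simplified the hierarchy and lowered the randomized bound to $O(n^2\log^{19}n\log U)$. They also obtained a deterministic $O(n^2\log^{46}n\log U)$ bound for the special case of vertex capacities. For edge capacities, they note that the available deterministic cut-matching games bring back a factor $n^{o(1)}$. Most recently, Haeupler, Jiang, and Saranurak~\cite{HJS26} used length-constrained expander hierarchies to find minimum-cost flows in randomized $n^{2+o(1)}$ time.

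We show that the weights can be found without expanders. This removes the randomness and improves the flow bounds of all three papers.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a simple directed graph with $n$ vertices and capacities in $\{1,\dots,U\}$, computes a maximum $s$-$t$ flow in $O(n^2\log^4 n\log(nU))$ time.
\end{theorem}

\begin{theorem}\label{thm:mincost}
There is a deterministic algorithm that, given such a graph with integer supplies and integer costs in $[-C,C]$, computes a minimum-cost flow or reports infeasibility in $O(n^2\log^5 n\log(nU)\log(nC))$ time.
\end{theorem}

For polynomially bounded inputs the two bounds are $O(n^2\log^5 n)$ and $O(n^2\log^7 n)$. The usual reductions give the first bound for vertex-capacitated flow and bipartite matching as well. We know of no earlier deterministic $\tO(n^2)$ bound for edge-capacitated maximum flow or for minimum-cost flow, whatever the technique. On graphs with $m\le n^{2-\Omega(1)}$, the almost-linear algorithms remain faster.

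\para{The Algorithm in Brief}
Weighted push-relabel inspects an edge of weight $w$ only when a label has moved by about $w$. It is fast if, for every $k$, each vertex has $O(k)$ out-edges of weight at most $k$. We start with large weights and reduce them gradually, with a penalty that preserves this condition. Each reduction is guided by one run of push-relabel under the current weights. In the end, a weight is held up by the penalty only where many vertices have nearby labels. Such crowded places cover only $O(n)$ of the label range, and a threshold outside them gives a minimum cut.

Within a run, flow is pushed along paths and cycles of the residual graph, and the only nontrivial data structure is the link-cut tree~\cite{ST83}. Unlike in~\cite{BBST24}, the flows are fractional and are rounded at the end. The weights change by averaging steps, which we analyze with a convex potential in the manner of multiplicative weights.

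\para{Related Ideas}
Our push-relabel algorithm combines the lazy edge inspection of~\cite{BBST24} with $\eps$-relaxation for convex costs~\cite{BPT97}. The condition on the weights resembles spreading metrics~\cite{ENRS00} and the labels of the dense incremental topological ordering algorithm of~\cite{BFGT16}. Charging distance to dense neighborhoods is familiar from Bernstein and Chechik~\cite{BC16}. Damped steps against an exponential penalty come from Plotkin, Shmoys, and Tardos~\cite{PST95}, and our convergence proof is similar in spirit to iterative refinement~\cite{AKPS19}. Flows prescribed by label differences also appear in~\cite{Li26,LW26}. The new parts are the fan certificate that replaces the hierarchy, its construction, and the proximity lemma for costs.

\para{Future Work}
Our labels range over $\Omega(n)$ values, so the algorithm takes quadratic time even on sparse graphs. Matching the $\tO(m+n^{1.5})$ bound deterministically remains open.

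\para{Organization}
Section~\ref{sec:overview} is an informal overview, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:pr} gives the push-relabel algorithm. Section~\ref{sec:maxflow} defines fan certificates and derives Theorem~\ref{thm:main} from them, and Section~\ref{sec:mincost} derives Theorem~\ref{thm:mincost}. Section~\ref{sec:build} constructs the certificates. The appendices cover dynamic trees, capacity scaling, and numerical precision.

\section{Technical Overview}\label{sec:overview}

We ignore costs until the last subsection. Each vertex has a label $\ell_v\in[0,h]$ with $h=\Theta(n)$, and flow moves toward lower labels.

\subsection{Fans in Place of Expanders}

Push-relabel with weights $w$ takes time roughly $h\sum_e 1/w_e$. This is $\tO(n^2)$ if every vertex has $O(k)$ out-edges of weight at most $k$, for all $k$. The price is that a residual edge may descend by about $w_e$. To prove that the flow is maximum, we need a threshold that almost no residual capacity crosses downward.

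Suppose that whenever a residual edge descends by $R$, there are $\Omega(R)$ vertices with labels within $O(R)$ of its ends. Then each such edge lies in an interval whose length is at most a constant times the number of labels in it. The union of these intervals has length $O(n)$. If $h$ is a large enough multiple of $n$, some threshold avoids all of them. In our algorithm, the $\Omega(R)$ vertices are out-neighbors of a single vertex, and we call the edges leading to them a \emph{fan}.

\subsection{A Convex Program for the Weights}

Write $d_e=\ell_u-\ell_v$ for $e=(u,v)$. The minimum cut linear program charges $c_e\max\{d_e,0\}$ to $e$. Equivalently, it charges $\frac{c_e}{2}(w_e+d_e)$ subject to $w_e\ge|d_e|$. We use these variables $w_e$ as the weights.

For each vertex $u$ and each power of two $k$, we define a \emph{load}. It is a smoothed count of the out-edges of $u$ with weight $O(k)$, divided by $k$. We add to the objective a penalty that is negligible at load $1$ and prohibitive at load $2$. Loads then stay below $2$, which keeps push-relabel fast. At the optimum, descending residual capacity is caused only by the penalty. It therefore occurs only where a load exceeds $1$, and such a load provides a fan.

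\subsection{Solving the Program}

The penalty couples the edges at a vertex, but its linearization in the loads does not. We solve the linearized problem with the extra constraint that each new weight $w'_e$ is at least $w_e/2$. This constraint has two uses. Push-relabel only needs a precision proportional to $w_e$ on $e$, and the new loads are $O(1)$. The constraint costs only a constant factor in progress.

After one run, either the new flow halves the duality gap, or a step of size $\Theta(1/\log n)$ toward the new labels and weights lowers the objective by an $\Omega(1/\log n)$ fraction of the gap. For polynomially bounded capacities, $O(\log^2 n)$ runs therefore make the gap inverse polynomial.

One difficulty remains. Push-relabel makes errors of about $w_e/\log n$, which can far exceed the gap. We absorb them by moving the thresholds used in the smoothed counts. Moving a threshold could undo our progress, so we add a little friction that resists changes to the previous primal solution. The friction is at least as large as the error, which forces every move to have the harmless sign.

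\subsection{Adding Costs}

With costs, we show that labels with a fan certificate are within $O(n\log n)$ of an optimal dual solution in every coordinate. We take $h$ to be a larger multiple of $n\log n$. One certificate then halves the side length of a box that is known to contain an optimal dual solution.

\section{Preliminaries}\label{sec:prelim}

\para{General Notation}
Let $y^+=\max\{y,0\}$ and $y^-=(-y)^+$. Logarithms are binary, and powers of two may have negative exponents. For $I\subseteq\R$, $|I|$ is its Lebesgue measure. A function on vertices is extended to sets by summation. We use a word RAM with $\Theta(\log(nUC))$-bit words, where $C\ge1$, and $C=1$ for maximum flow.

\para{Graphs and Flows}
Graphs are directed and simple, with $n\ge2$ and $m\ge1$. Antiparallel edges are allowed. The set of edges leaving $u$ is $E(u)$. An \emph{instance} consists of a graph $G=(V,E)$, positive integer capacities $c$, supplies $b\in\Z^V$, and costs $\kappa\in\R^E$.

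A \emph{pseudoflow} is a vector $f$ with $0\le f\le c$. Its net outflow at $v$ is $f^{\out}(v)$, and its \emph{excess} is $\ex(v)=b_v-f^{\out}(v)$. It is a \emph{feasible flow} if all excesses are zero. We write
\[
r_e=c_e/2,\qquad x_e=f_e-r_e,\qquad \rho_e=r_e-|x_e|=\min\{f_e,\,c_e-f_e\}.
\]
Thus $\rho_e$ is the residual capacity that $e$ has in both directions.

\para{Labels and Violations}
Given labels $\ell\in\R^V$, the \emph{drop} of $e=(u,v)$ is $d_e=\ell_u-\ell_v-\kappa_e$. Given also a pseudoflow and a height $h$, define
\begin{align*}
\viol_e(d_e)&=r_e|d_e|-x_ed_e=(c_e-f_e)\,d_e^++f_e\,d_e^-,\\
\viol_v(\ell_v)&=h\,\ex^+(v)-\ex(v)\,\ell_v=\ex^+(v)(h-\ell_v)+\ex^-(v)\,\ell_v.
\end{align*}
These are nonnegative when $\ell\in[0,h]^V$. Put
\[
A(f)=h\,\ex^+(V)+\kappa\cdot f,\qquad \Lambda(\ell,w)=\sum_e r_e(w_e+d_e)-b\cdot\ell .
\]
Since $\sum_v f^{\out}(v)\ell_v=\sum_e f_e(d_e+\kappa_e)$, all $\ell\in\R^V$ and $w\in\R^E$ satisfy
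\begin{equation}\label{eq:identity}
\sum_v\viol_v(\ell_v)+\sum_e(r_ew_e-x_ed_e)=A(f)+\Lambda(\ell,w).
\end{equation}
Taking $w=|d|$ gives
\begin{equation}\label{eq:dual}
\sum_v\viol_v(\ell_v)+\sum_e\viol_e(d_e)=A(f)+D(\ell),\qquad\text{where } D(\ell)=\sum_e c_ed_e^+-b\cdot\ell.
\end{equation}

\begin{fact}[Duality, see~\cite{AMO93}]\label{fact:duality}
If a feasible flow exists and $\|\kappa\|_\infty\le C$, then $D$ attains its minimum over $\R^V$ at a point of $[0,nC]^V$. For any minimizer, the minimum-cost flows are exactly the feasible flows with $\viol_e(d_e)=0$ for all $e$.
\end{fact}

\begin{fact}[\cite{ST83,KP15}]\label{fact:round}
Each of the following takes $O(n+m\log n)$ deterministic time: (a) subtracting cycles from a pseudoflow until its support is acyclic; (b) turning a fractional $s$-$t$ flow under integer capacities into an integral one of at least the same value.
\end{fact}

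\para{Covering by Intervals}
We use the classical covering argument behind the Hardy--Littlewood maximal inequality.

\begin{fact}\label{fact:cover}
Let $\mu_1,\mu_2$ be Borel measures on $\R$ that are finite on bounded sets. If $B$ is a union of bounded open intervals $I$, each with $\mu_1(I)\le\mu_2(I)$, then $\mu_1(B)\le2\mu_2(\R)$.
\end{fact}
\begin{proof}
Any compact subset of $B$ is covered by finitely many of the intervals. In a minimal such cover, no point lies in three intervals. The bound follows for compact subsets, and then for $B$ by inner regularity.
\end{proof}

\section{Push-Relabel Algorithm}\label{sec:pr}

In our version of push-relabel, each edge has a \emph{response function}. It states how much flow the edge should carry at a given label difference. The algorithm meets these requests up to a precision that depends on the edge.

\begin{theorem}[Push-Relabel]\label{thm:pr}
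Consider an instance and a power of two $h$. Suppose each edge $e$ has a power of two $\Delta_e\le h$ and a nondecreasing function $F_e:\R\to[0,c_e]$ that can be evaluated in $O(\log n)$ time. Let $\Delta_{\min}=\min_e\Delta_e$. In time
\[
O\Big(\Big(\frac{nh}{\Delta_{\min}}+\sum_e\frac{h}{\Delta_e}\Big)\log n\Big),
\]
Algorithm~\ref{alg:pr} finds a pseudoflow $f$ and labels $\ell\in[0,h]^V$ such that
\begin{enumerate}[(i)]
\item $\viol_v(\ell_v)=0$ for every vertex $v$, and
\item $F_e(\ell_u-\ell_v-2\Delta_e)\le f_e\le F_e(\ell_u-\ell_v+2\Delta_e)$ for every edge $e=(u,v)$.
\end{enumerate}
\end{theorem}

\subsection{Implementation}

An edge $e=(u,v)$ sees only the rounded difference
$\hat d_e=\Delta_e(\lfloor\ell_u/\Delta_e\rfloor-\lfloor\ell_v/\Delta_e\rfloor)$.
Its \emph{quota} is $F_e(\hat d_e)$. The residual arc $u\to v$ is \emph{admissible} if $f_e$ is below the quota, and the arc $v\to u$ is admissible if $f_e$ is above it. The \emph{room} of an admissible arc is $|f_e-F_e(\hat d_e)|$. A vertex $v$ is \emph{active} if $\ex(v)>0$ and $\ell_v<h$. It is \emph{absorbing} if $\ex(v)<0$ or $\ell_v=h$.

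\begin{algorithm}[ht]
\caption{\textsc{PushRelabel}}\label{alg:pr}
\DontPrintSemicolon
Set $\ell\gets0$ and $f_e\gets F_e(0)$ for all $e$.\;
\While{some vertex $u$ is active}{
Follow admissible arcs from $u$ until the walk meets an absorbing vertex, closes a cycle, or cannot continue. Let $v$ be its last vertex.\;
\uIf{$v$ is absorbing}{Push along the path the minimum of $\ex(u)$, the rooms on the path, and, if $\ex(v)<0$, the amount $-\ex(v)$.\;}
\uElseIf{the walk closed a cycle}{Push the minimum room on the cycle around it.\;}
\Else{Relabel $v$ by setting $\ell_v\gets\ell_v+\Delta_{\min}$.\;}
}
\Return $(f,\ell)$.\;
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:pr}}

\para{Vertices}
No step creates a negative excess, and a vertex with negative excess is never relabeled. Such a vertex therefore has label $0$. At termination, every vertex with positive excess has label $h$. This proves (i).

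\para{Edges}
We claim that $F_e(\hat d_e-\Delta_e)\le f_e\le F_e(\hat d_e+\Delta_e)$ at all times. This holds initially, and a push only moves $f_e$ toward its quota. Suppose that relabeling the tail of $e$ raises $\hat d_e$ by $\Delta_e$. The tail had no admissible out-arc, so $f_e$ is at least the old quota, which is the new lower bound. The upper bound does not decrease. Relabeling the head is symmetric. Since $|\hat d_e-(\ell_u-\ell_v)|<\Delta_e$, the claim implies (ii).

\para{Running Time}
There are at most $nh/\Delta_{\min}$ relabels, and $\hat d_e$ changes at most $2h/\Delta_e$ times. Once $f_e$ equals its quota, it stays fixed until $\hat d_e$ changes. So at most $\sum_e2h/\Delta_e$ pushes use up the room of an arc. Every other push brings the excess of one of its endpoints to zero. No vertex ever becomes active or acquires a negative excess, so there are at most $n$ such pushes. Appendix~\ref{app:trees} implements the algorithm in $O(\log n)$ amortized time for each relabel, push, and change of some $\hat d_e$. \qed

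\section{Solving Maximum Flow}\label{sec:maxflow}

\subsection{Fan Certificates}

\begin{definition}[Fan]\label{def:fan}
Given labels $\ell$, a \emph{fan} with center $u$ and radius $R\in(0,6n]$ is a nonzero vector $\nu\in\R_{\ge0}^E$, supported on $E(u)$, such that every edge $e$ in its support has
\[
|d_e|<R\qquad\text{and}\qquad \nu_e\le14\|\nu\|_1/R .
\]
\end{definition}

The support of a fan has at least $R/14$ edges. Their heads are distinct because $G$ is simple.

\begin{definition}[Fan certificate]\label{def:cert}
A pseudoflow $f$ and labels $\ell\in[0,h]^V$ are \emph{$\eta$-certified} if there is a finite family of fans, with sum $\bar\nu$, such that all vertices $v$ and edges $e$ satisfy
\begin{enumerate}[label=(C\arabic*)]
\item\label{c1} $\viol_v(\ell_v)\le\eta$,
\item\label{c2} $\viol_e(d_e)\le\bar\nu_e|d_e|+\eta$, and
\item\label{c3} $\bar\nu_e\le\rho_e+\eta$.
\end{enumerate}
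\end{definition}

Condition~\ref{c2} says that the fans account for the residual capacity that violates complementary slackness. Condition~\ref{c3} says that they fit into the residual graph in both directions. We need it only when there are costs. The next theorem is proved in Section~\ref{sec:build}.

\begin{theorem}\label{thm:cert}
Consider an instance whose costs are dyadic rationals of $O(1)$ words. Let $h\ge n$ and $N\ge\max\{2^{10},h,\|c\|_\infty,\|b\|_\infty\}$ be powers of two, where $N$ fits in $O(1)$ words. An $N^{-6}$-certified pair $(f,\ell)$ can be computed deterministically in $O(nh\log^2n\log^3N)$ time.
\end{theorem}

\subsection{From a Certificate to a Maximum Flow}

For $S\subseteq V$, let $c(S,\overline S)$ be the capacity of the edges leaving $S$. The residual capacity leaving $S$ is $c_f(S)=c(S,\overline S)-f^{\out}(S)\ge0$.

\begin{lemma}\label{lem:cut}
If $\kappa=0$, $h\ge64n$, and $(f,\ell)$ is $\eta$-certified, then some $S\subseteq V$ satisfies
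\begin{equation}\label{eq:cut}
c_f(S)+\ex^-(S)+\ex^+(\overline S)\le n\eta .
\end{equation}
\end{lemma}
\begin{proof}
For a fan with center $u$ and radius $R$, the interval $(\ell_u-R,\ell_u+R)$ contains the labels of at least $R/14$ vertices. Let $B$ be the union of these intervals. Apply Fact~\ref{fact:cover} with Lebesgue measure and with the measure that has mass $28$ at the label of each vertex. It gives $|B|\le56n$, so $T=(0,h)\setminus B$ has $|T|\ge8n$.

Take $S=\{v:\ell_v>\beta\}$ and integrate the left side of~\eqref{eq:cut} over $\beta\in T$. A vertex contributes at most $\viol_v(\ell_v)\le\eta$. An edge with $\bar\nu_e>0$ contributes nothing, because the whole interval between its two labels lies in $B$. Any other edge contributes at most $\viol_e(d_e)\le\eta$. The average over $T$ is thus at most $(n+m)\eta/(8n)\le n\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
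By Lemma~\ref{lem:scaling}, it suffices to achieve $O(n^2\log^5n)$ time when $U\le2n^3$. Set $\kappa=0$, $b_s=nU$, $b_t=-nU$, and $b_v=0$ elsewhere. Let $h$ be the least power of two that is at least $64n$. Apply Theorem~\ref{thm:cert} with the smallest allowed $N$, which is $n^{O(1)}$.

For the analysis, fix $S$ from Lemma~\ref{lem:cut} and note that $n\eta<1$. Every pseudoflow has $\ex(s)\ge1$ and $\ex(t)\le-1$. Hence $s\in S$ and $t\notin S$.

We turn $f$ into an $s$-$t$ flow. First make its support acyclic, which changes no excess. Next visit the vertices other than $s,t$ in reverse topological order, and remove any positive excess by reducing inflow. This pass lowers the excess of each $v$ by at most $\ex^+(v)$ in total, so it lowers $f^{\out}(S)=\ex(\overline S)-b(\overline S)$ by at most $\ex^+(\overline S)$. It increases no $\ex^-(v)$. Finally, visit the same vertices in topological order and remove any negative excess by reducing outflow. By symmetry, this lowers $f^{\out}(S)$ by at most the original $\ex^-(S)$.

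The result is an $s$-$t$ flow. By~\eqref{eq:cut}, its value exceeds $c(S,\overline S)-1$. Fact~\ref{fact:round} turns it into an integral flow of value $c(S,\overline S)$, which is maximum.
\end{proof}

\section{Solving Minimum-Cost Flow}\label{sec:mincost}

The algorithm for costs rests on the following lemma. In this section, a \emph{minimizer} is a minimizer of $D$ over $\R^V$.

\begin{lemma}[Proximity]\label{lem:prox}
Let $h$, $N$, and $(f,\ell)$ be as in Theorem~\ref{thm:cert}. If $[0,h]^V$ contains a minimizer, then some minimizer $\ell^*$ has $\|\ell^*-\ell\|_\infty\le2^{16}\,n\log N$.
\end{lemma}

\subsection{Cost Scaling}

\begin{proof}[Proof of Theorem~\ref{thm:mincost}]
By Lemma~\ref{lem:scaling}, it suffices to solve a feasible instance with $U\le2n^3$ in $O(n^2\log^6n\log(nC))$ time. Feasibility gives $b(V)=0$ and $\|b\|_\infty\le nU$. Let $N\ge2^{30}n^2U$ and then $h\ge2^{19}n\log N$ be the least such powers of two. Then $h\le N$.

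We maintain a vector $\pi$ and a power of two $\mu$ such that the box $\pi+\mu[0,h]^V$ contains a minimizer. By Fact~\ref{fact:duality}, we can start with $\pi=0$ and $\mu\in[C,2C)$. In each round, consider the costs $\kappa'_e=(\kappa_e-\pi_u+\pi_v)/\mu$ for $e=(u,v)$. Their dual objective $D'$ satisfies $D(\pi+\mu\ell)=\mu D'(\ell)-b\cdot\pi$, so $D'$ has a minimizer in $[0,h]^V$. Theorem~\ref{thm:cert} and Lemma~\ref{lem:prox} give labels $\ell$ within $h/8$ of a minimizer $\ell^*$ of $D'$. Then $\ell^*_v-\lfloor\ell_v\rfloor+h/4\in[0,h/2]$ for all $v$. So the update
\[
\pi_v\gets\pi_v+\mu(\lfloor\ell_v\rfloor-h/4),\qquad \mu\gets\mu/2
\]
preserves the invariant. A round takes $O(n^2\log^6n)$ time. After $O(\log(nC))$ rounds we have $\mu h\le1/(4n)$. All the costs $\kappa'$ are dyadic with $O(\log(nC))$ bits.

Let $\ell^*$ be a minimizer in the final box. The fractional parts of the $\pi_v$ leave a gap of at least $1/n$ on the unit circle. By sorting them, we find a shift $\beta_0$ such that every $\pi_v+\beta_0$ has fractional part at most $1-1/n$. Then $\lfloor\ell^*+\beta\rfloor=\lfloor\pi+\beta_0\rfloor$, coordinatewise, for all $\beta\in[\beta_0,\beta_0+1/(2n)]$.

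Now let $\beta$ be uniform in $[\beta_0,\beta_0+1]$. The difference $\lfloor\ell^*_u+\beta\rfloor-\lfloor\ell^*_v+\beta\rfloor$ takes at most two values, which are consecutive integers, and its mean is $\ell^*_u-\ell^*_v$. Since $\kappa$ is integral and $b(V)=0$, the mean of $D(\lfloor\ell^*+\beta\rfloor)$ is $D(\ell^*)$. So $\lfloor\ell^*+\beta\rfloor$ is almost surely a minimizer, and hence $\lfloor\pi+\beta_0\rfloor$ is one.

Under these labels, saturate the edges with positive drop and empty those with negative drop. One maximum flow computation routes the remaining supplies through the edges with zero drop. By Fact~\ref{fact:duality}, it succeeds and gives a minimum-cost flow.
\end{proof}

\subsection{Proof of the Proximity Lemma}

Let $\eta=N^{-6}$. Among the minimizers in $[0,h]^V$, let $\ell^*$ be closest to $\ell$ in Euclidean norm, and let $d^*$ be its drops. Put $y=\ell^*-\ell$, and let $J$ be the smallest interval containing $0$ and all the $y_v$. It suffices to bound $|J|$.

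For $e=(u,v)$, let $I_e$ be the open interval between $y_u$ and $y_v$, so that $|I_e|=|d_e^*-d_e|$. The \emph{window} of a fan $\nu$ with center $u$ and radius $R$ is $W_\nu=(y_u-R,y_u+R)$. Define the following functions on $\R$:
\[
\Up_\nu=\|\nu\|_1\mathbf 1_{W_\nu},\qquad \Down_\nu=\sum_{e:\,|I_e|>R}\nu_e\mathbf 1_{I_e}.
\]
Let $\Up$ and $\Down$ be their sums over the fans of the certificate.

\begin{claim}\label{clm:threshold}
There is a function $\Err\ge0$ with $\int\Err\le1$ such that $\mathbf 1_J+\Down\le\Up+\Err$ almost everywhere.
\end{claim}
\begin{proof}
The left side vanishes outside $J$. Let $\beta\in J$ differ from $0$ and from all the $y_v$. Put $S=\{v:y_v>\beta\}$ if $\beta>0$, and $S=\{v:y_v<\beta\}$ if $\beta<0$. This set is nonempty. Starting from $\ell^*$, move the labels in $S$ toward $\ell$ at unit speed. For a short time, this stays in the box and gets closer to $\ell$, so it increases $D$. As $D$ is piecewise linear with integer gradients, the initial rate of increase is at least $1$. We bound this rate from above using~\eqref{eq:dual}.

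The vertices contribute at most $\ex^+(S)$ if $\beta>0$, and at most $\ex^-(S)$ if $\beta<0$. We put this amount into $\Err$. Its integral is $\sum_v(\ex^+(v)y_v^++\ex^-(v)y_v^-)$. Since $\ell^*\in[0,h]^V$, this is at most $\sum_v\viol_v(\ell_v)\le n\eta$.

An edge contributes only if $\beta\in I_e$. In that case its drop moves from $d^*_e$ toward $d_e$ at unit speed. There are two cases.
\begin{itemize}
\item Suppose $d_e^*$ lies in the closed interval between $0$ and $d_e$. Then $|I_e|\le|d_e|$, and the rate is $\viol_e(d_e)/|d_e|\le\bar\nu_e+\eta/|d_e|$ by~\ref{c2}.
\item Otherwise $d_e^*\ne0$ and the drop moves toward $0$. The rate is then at most $-\rho_e\le-\bar\nu_e+\eta$ by~\ref{c3}.
\end{itemize}
We put the terms with $\eta$ into $\Err$. They integrate to at most $2h\eta$ per edge, so $\int\Err\le(n+2hm)\eta\le1$.

It remains to split $\pm\bar\nu_e$ among the fans. Let $e$ lie in the support of a fan $\nu$ of radius $R$, so that $|d_e|<R$. If $|I_e|>R$, then $e$ is in the second case and contributes $-\nu_e$. If $|I_e|\le R$, then $I_e\subseteq W_\nu$ and $e$ contributes at most $\nu_e$. The fan thus contributes at most $\Up_\nu(\beta)-\Down_\nu(\beta)$.
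\end{proof}

Where few of the points $y_v$ are nearby, the edges of a fan must be stretched, and $\Down$ outweighs $\Up$. To use this, put $L=5\log N\ge50$ and define open sets $B_0\subseteq B_1\subseteq\dots\subseteq B_L$ as follows.
\begin{itemize}
\item $B_0$ is the union of the bounded open intervals $I$ such that $y_v\in I$ for at least $|I|/(504L)$ vertices $v$.
\item $B_{j+1}$ is the union of the bounded open intervals $I$ with $|I\setminus B_j|\le|I|/L$.
\end{itemize}
Fact~\ref{fact:cover} gives $|B_0|\le1008Ln$. The intervals that define $B_{j+1}$ satisfy $|I\setminus B_j|\le|I\cap B_j|/(L-1)$, so the same fact gives $|B_{j+1}\setminus B_j|\le2|B_j|/(L-1)$. Therefore
\begin{equation}\label{eq:BL}
|B_L|\le e^{2L/(L-1)}|B_0|\le8064Ln .
\end{equation}

\begin{claim}\label{clm:double}
For $0\le j<L$, we have $\int_{\R\setminus B_j}\Down\ge2\int_{\R\setminus B_{j+1}}\Up$.
\end{claim}
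\begin{proof}
We prove this for a single fan $\nu$ with center $u$ and radius $R$. We may assume that some $\beta\in W_\nu$ lies outside $B_{j+1}$, as otherwise the right side is zero.

The interval $(y_u-9LR,y_u+9LR)$ contains $\beta\notin B_0$. So it contains $y_v$ for fewer than $R/28$ vertices $v$. By Definition~\ref{def:fan}, the edges from $u$ to these vertices hold at most half of $\|\nu\|_1$.

For any other edge $e$ of the fan, $I_e$ contains $(y_u,y_u+9LR)$ or $(y_u-9LR,y_u)$. Assume the former, by symmetry. The interval $(y_u-R,y_u+9LR)$ contains $\beta\notin B_{j+1}$, so its part outside $B_j$ has length more than $9R$. Hence $|I_e\setminus B_j|\ge8R$. Summing over these edges gives
$\int_{\R\setminus B_j}\Down_\nu\ge4R\|\nu\|_1=2\int_\R\Up_\nu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
Let $M_j=\int_{\R\setminus B_j}\Up$, and suppose that $|J\setminus B_L|\ge2$. Integrate Claim~\ref{clm:threshold} over $\R\setminus B_j$. For $j=L$ this gives $M_L\ge1$. For $j<L$, together with Claim~\ref{clm:double}, it gives $M_j\ge2M_{j+1}$. So $M_0\ge2^L=N^5$. On the other hand, every radius is at most $6n$, and~\ref{c3} gives $M_0\le12n\sum_e\bar\nu_e\le12N^4$. This is a contradiction. By~\eqref{eq:BL}, we conclude that $\|y\|_\infty\le|J|\le8064Ln+2\le2^{16}n\log N$.
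\end{proof}

\section{Building a Fan Certificate}\label{sec:build}

We now prove Theorem~\ref{thm:cert}. This section uses exact arithmetic, and Appendix~\ref{app:precision} adds the rounding that keeps every number within $O(1)$ words. We have not optimized the constants. We often use $n\le h\le N$, $m\le N^2$, and $N\ge2^{10}$.

\subsection{Setup}

Let $\lambda=\log N$, $p=40\lambda$, and $\eps=2^{-18}/\lambda$. Let $\theta$ be the largest power of two that is at most $2^{-17}/p$. The set $\cK$ of \emph{scales} consists of the powers of two in $[1/32,2n)$.

\para{The Penalty}
Let $a:[0,\infty)\to(0,\infty)$ be the piecewise linear function with $a(j/p)=2^jN^{-60}$ for integers $j\ge0$. The \emph{penalty} is $\Psi(g)=\int_0^ga$, which is convex and increasing. We have
\begin{equation}\label{eq:a}
a(1)=N^{-20},\qquad a(2)=N^{20},\qquad \Psi(2)\ge a(2)/(2p)\ge N^{19}.
\end{equation}
The slope of $a$ is everywhere at most $p\,a$, and $a(g+1/p)=2a(g)$. Taylor's formula therefore gives
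\begin{equation}\label{eq:taylor}
\Psi(g+\gamma)\le\Psi(g)+a(g)\gamma+p\,a(g)\gamma^2\qquad\text{whenever }-g\le\gamma\le1/p.
\end{equation}

\begin{definition}[States]
A \emph{primal state} $X=(f,z)$ is a pseudoflow $f$ and a vector $z\in\R_{\ge0}^{E\times\cK}$ such that $z_e:=\sum_kz_{e,k}\le\rho_e$ for all $e$.

A \emph{dual state} $Y=(\ell,w,\tau)$ consists of labels $\ell\in[0,h]^V$, \emph{weights} $w_e\ge|d_e|$, and \emph{targets} $\tau\in\R^{E\times\cK}$. Its \emph{shortfalls}, \emph{loads}, and \emph{multipliers} are
\[
\sigma_{e,k}=(\tau_{e,k}-w_e)^+,\qquad g_{u,k}=\frac1{2k^3}\sum_{e\in E(u)}\sigma_{e,k}^2,\qquad \alpha_{u,k}(Y)=\frac{a(g_{u,k})}{k^3}.
\]
The state $Y$ is \emph{regular} if $\tau_{e,k}\in[k,3k]$ and $g_{u,k}\le2$ for all $e$, $u$, and $k$.
\end{definition}

The dual states form a convex set, and each load is a convex function on it. In a sum over edges $e$, the letter $u$ denotes the tail of $e$. Regular states have the weights that push-relabel needs.

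\begin{lemma}\label{lem:spread}
Let $Y$ be regular. For each vertex $u$ and each power of two $k\ge1/32$, at most $16k$ edges of $E(u)$ have $w_e\le k/2$. Consequently, every weight exceeds $1/64$, and $\sum_e1/w_e=O(n\log n)$.
\end{lemma}
\begin{proof}
For $k\in\cK$, each such edge adds at least $1/(8k)$ to $g_{u,k}\le2$. For larger $k$ the bound follows from $|E(u)|<n$. The case $k=1/32$ shows that no weight is at most $1/64$. For each $k\in\cK$, the edges of $E(u)$ with $w_e\in(k/4,k/2]$ add at most $64$ to the sum. The remaining edges of $E(u)$ have $w_e>n/2$ and add at most $2$.
\end{proof}

\subsection{The Gap}

For any positive vector $\alpha\in\R^{V\times\cK}$, define the \emph{gap}
\begin{equation}\label{eq:gap}
\begin{split}
Q_\alpha(X,Y)={}&\sum_v\viol_v(\ell_v)+\sum_e\big((r_e-z_e)w_e-x_ed_e\big)\\
&+\sum_{e,k}\Big(\frac{(z_{e,k}-\alpha_{u,k}\sigma_{e,k})^2}{2\alpha_{u,k}}+z_{e,k}(w_e-\tau_{e,k})^+\Big).
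\end{split}
\end{equation}
We write $Q(X,Y)$ when $\alpha=\alpha(Y)$. We call the three kinds of summands \emph{vertex}, \emph{edge}, and \emph{scale} terms. All are nonnegative, since an edge term is at least $(\rho_e-z_e)w_e$.

Expand the squares, and use~\eqref{eq:identity} and $(w_e-\tau_{e,k})^+=\sigma_{e,k}+w_e-\tau_{e,k}$. This gives a second form of the gap:
\begin{equation}\label{eq:split}
Q_\alpha(X,Y)=A(f)+\sum_{e,k}\frac{z_{e,k}^2}{2\alpha_{u,k}}+\Lambda(\ell,w)-z\cdot\tau+\sum_{u,k}k^3\alpha_{u,k}\,g_{u,k}.
\end{equation}
For fixed $\alpha$, only the term $z\cdot\tau$ depends on both states. Our potential function is
\[
\Phi_X(Y)=\Lambda(\ell,w)-z\cdot\tau+\sum_{u,k}\Psi(g_{u,k}).
\]
The gap limits how far the potential can fall, and a small gap gives a certificate.

\begin{lemma}\label{lem:lower}
For every primal state $X$ and all dual states $Y,\widetilde Y$, we have $\Phi_X(\widetilde Y)\ge\Phi_X(Y)-Q(X,Y)$.
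\end{lemma}
\begin{proof}
Let $\alpha=\alpha(Y)$. By convexity, $\Psi(\tilde g_{u,k})-\Psi(g_{u,k})\ge k^3\alpha_{u,k}(\tilde g_{u,k}-g_{u,k})$. With~\eqref{eq:split}, this gives $\Phi_X(\widetilde Y)-\Phi_X(Y)\ge Q_\alpha(X,\widetilde Y)-Q_\alpha(X,Y)$. Finally, $Q_\alpha(X,\widetilde Y)\ge0$.
\end{proof}

\begin{lemma}\label{lem:small}
If $Y$ is regular and $Q(X,Y)\le N^{-40}$, then $(f,\ell)$ is $N^{-6}$-certified.
\end{lemma}
\begin{proof}
For each pair $(u,k)$ with $g_{u,k}>1$, set $R=3k$ and $\nu_e=\alpha_{u,k}\sigma_{e,k}$ for $e\in E(u)$. We check that this is a fan. An edge in its support has $|d_e|\le w_e<\tau_{e,k}\le R$. Each shortfall is at most $3k$ and their squares sum to more than $2k^3$, so the shortfalls sum to more than $2k^2/3$. Hence $\nu_e/\|\nu\|_1\le9/(2k)\le14/R$.

By~\eqref{eq:a} and $k^{-3}\le N^2$, every multiplier is at most $N^{22}$. The scale terms then give $|z_{e,k}-\alpha_{u,k}\sigma_{e,k}|\le\sqrt2\,N^{-9}$. If $g_{u,k}\le1$, then $\alpha_{u,k}\sigma_{e,k}\le N^{-18}\cdot6n\le N^{-16}$. There are at most $N$ scales, so
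\[
|z_e-\bar\nu_e|\le2N^{-8}.
\]
This proves~\ref{c3}, and~\ref{c1} is immediate from~\eqref{eq:gap}.

For~\ref{c2}, since $w_e\ge|d_e|$ and $z_e\le r_e$, we have
\[
\viol_e(d_e)\le\big((r_e-z_e)w_e-x_ed_e\big)+z_e|d_e|\le N^{-40}+z_e|d_e|.
\]
If $w_e\le12n$, then $z_e|d_e|\le\bar\nu_e|d_e|+24N^{-7}$. Otherwise $w_e-\tau_{e,k}\ge w_e/2$ for every $k$, and the scale terms give $z_e|d_e|\le z_ew_e\le2N^{-40}$. In both cases~\ref{c2} holds.
\end{proof}

\subsection{One Run of Push-Relabel}

In the next lemma, primed quantities refer to the output states.

\begin{lemma}\label{lem:respond}
Let $X$ be a primal state, let $Y$ be regular, and let $\alpha=\alpha(Y)$. There is a procedure $\textsc{Respond}(X,Y)$ that runs in $O(nh\log^2n\log N)$ time and returns a primal state $X'$ and a dual state $Y'$ such that
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{r1} $z'_{e,k}=\alpha_{u,k}\sigma'_{e,k}$ for all $e,k$,
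\item\label{r2} $(z'_{e,k}-z_{e,k})(\tau'_{e,k}-\tau_{e,k})\le0$ and $|\tau'_{e,k}-\tau_{e,k}|\le48\eps k$ for all $e,k$,
\item\label{r3} $Q_\alpha(X',Y')\le\frac34\,Q_\alpha(X',Y)$, and
\item\label{r4} $g'_{u,k}\le2^{12}$ for all $u,k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_e$ be the largest power of two that is at most $\min\{\eps w_e,h\}$. Most of the proof concerns a single edge $e$ with tail $u$, so we omit the indices $e$ and $u$. Note that $2\Delta\le w/4$.

\para{The Response Function}
For $\omega\in\R$, define
\[
\zeta_k(\omega)=\operatorname{median}\big\{\alpha_k(\tau_k-\omega-2\Delta)^+,\ z_k,\ \alpha_k(\tau_k-\omega+2\Delta)^+\big\},\qquad Z(\omega)=\sum_{k\in\cK}\zeta_k(\omega).
\]
The median is the friction of Section~\ref{sec:overview}. It keeps the old value $z_k$ whenever a shift of $\omega$ by at most $2\Delta$ would justify it. The function $Z$ is continuous, nonincreasing, and zero for large $\omega$. Let
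\[
K(y)=\begin{cases}0&\text{if }|y|\le w/2,\\ \operatorname{sign}(y)\,\big(r-Z(|y|)\big)^+&\text{otherwise.}\end{cases}
\]
This function is odd and nondecreasing, with values in $[-r,r]$. Run Theorem~\ref{thm:pr} with $F_e(y)=r+K(y-\kappa)$, and call the result $(f',\ell')$. Then $K(d'-2\Delta)\le x'\le K(d'+2\Delta)$. Since $K$ is odd and $K(\pm2\Delta)=0$, it follows that
\begin{equation}\label{eq:kilter}
x'd'\ge0\qquad\text{and}\qquad K(|d'|-2\Delta)\le|x'|\le K(|d'|+2\Delta).
\end{equation}

\para{The Primal State}
Let $\omega_0=\max\{w/2,\,|d'|-2\Delta\}$. Let $\omega$ be the least number with $\omega\ge\omega_0$ and $Z(\omega)\le\rho'$, where $\rho'=r-|x'|$. Set $z'_k=\zeta_k(\omega)$. Then $X'=(f',z')$ is a primal state. We need two properties of $\omega$.
\begin{enumerate}[(a)]
\item \emph{If $\omega>w/2$, then $Z(\omega)=\rho'$.} For $\omega>\omega_0$ this follows from continuity. Otherwise $\omega=|d'|-2\Delta$, and~\eqref{eq:kilter} gives $|x'|\ge r-Z(\omega)$, that is, $Z(\omega)\ge\rho'$.
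\item \emph{If $x'\ne0$, then $\omega\le|d'|+2\Delta$.} Here~\eqref{eq:kilter} gives $K(|d'|+2\Delta)\ge|x'|>0$. So $|d'|+2\Delta\ge\omega_0$ and $Z(|d'|+2\Delta)\le\rho'$.
\end{enumerate}

\para{The Dual State}
Set $w'=|d'|$ if $x'\ne0$, and $w'=\max\{\omega,|d'|\}$ otherwise. By (b),~\eqref{eq:kilter}, and $\omega\ge\omega_0$,
\begin{equation}\label{eq:wprime}
w'\ge|d'|,\qquad x'd'=|x'|\,w',\qquad |w'-\omega|\le2\Delta,\qquad w'\ge w/4 .
\end{equation}

For a scale $k$ with $w\ge12k$, set $\tau'_k=\tau_k$. Both $\omega-2\Delta$ and $w'$ are at least $w/4\ge\tau_k$. So $z'_k=\sigma'_k=0$, and~\ref{r1} and~\ref{r2} hold.

For a scale $k$ with $w<12k$, choose $\xi\in[-2\Delta,2\Delta]$ with $z'_k=\alpha_k(\tau_k-\omega+\xi)^+$. By the definition of $\zeta_k$, such a $\xi$ exists, and we can take $\xi=-2\Delta$ if $z'_k>z_k$ and $\xi=2\Delta$ if $z'_k<z_k$. Set
\[
\tau'_k=\tau_k+\xi+(w'-\omega).
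\]
Then $z'_k=\alpha_k(\tau'_k-w')^+$, which is~\ref{r1}. Since $|w'-\omega|\le2\Delta$, we have $\tau'_k\le\tau_k$ if $z'_k>z_k$, and $\tau'_k\ge\tau_k$ if $z'_k<z_k$. Also $|\tau'_k-\tau_k|\le4\Delta\le48\eps k$. This proves~\ref{r2}.

\para{The Gap}
The vertex terms of $Q_\alpha(X',Y')$ vanish by Theorem~\ref{thm:pr}(i), and its scale terms vanish by~\ref{r1}. By~\eqref{eq:wprime}, the term of our edge is $(\rho'-Z(\omega))\,w'$. If this is nonzero, then $\omega=w/2$ by (a), so $w'\le3w/4$. The term of the same edge in $Q_\alpha(X',Y)$ is at least $(\rho'-Z(\omega))\,w$. Summing over the edges proves~\ref{r3}.

\para{The Loads}
Only edges with $w<12k$ can have $\sigma'_k>0$. By Lemma~\ref{lem:spread} applied to $32k$, there are at most $512k$ of them in $E(u)$. Each has $\sigma'_k\le\tau'_k\le4k$. So $g'_{u,k}\le512k\cdot16k^2/(2k^3)=2^{12}$, which is~\ref{r4}.

\para{Running Time}
Each $F_e$ can be evaluated in $O(|\cK|)=O(\log n)$ time. Lemma~\ref{lem:spread} gives $\Delta_{\min}\ge\eps/128$ and
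\[
\sum_e\frac h{\Delta_e}\le2m+\frac{2h}{\eps}\sum_e\frac1{w_e}=O(nh\log n\log N).
\]
Push-relabel thus meets the stated bound. The function $Z$ is piecewise linear with $O(\log n)$ breakpoints, so all other work takes $O(\log^2n)$ time per edge and vertex.
\end{proof}

\subsection{Making Progress}

If the new primal state has a large gap with the old dual state, then a short step toward the new dual state lowers the potential.

\begin{lemma}\label{lem:progress}
In the setting of Lemma~\ref{lem:respond}, the dual state $Y_\theta=(1-\theta)Y+\theta Y'$ satisfies
\[
\Phi_X(Y_\theta)\le\Phi_X(Y)-\frac\theta8\,Q(X',Y).
\]
\end{lemma}
\begin{proof}
By convexity, each load of $Y_\theta$ is at most $g_{u,k}+\theta(g'_{u,k}-g_{u,k})$. By~\ref{r4}, the increment is at most $1/p$. The other terms of $\Phi_X$ are affine in the dual state. Since $\Psi$ is increasing, \eqref{eq:taylor} and~\eqref{eq:split} give
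\begin{equation}\label{eq:step}
\Phi_X(Y_\theta)-\Phi_X(Y)\le\theta\big(Q_\alpha(X,Y')-Q_\alpha(X,Y)\big)+p\theta^2\sum_{u,k}k^3\alpha_{u,k}(g'_{u,k}-g_{u,k})^2 .
\end{equation}

For the first term, \eqref{eq:split}, \ref{r2}, and~\ref{r3} give
\[
Q_\alpha(X,Y')-Q_\alpha(X,Y)=Q_\alpha(X',Y')-Q_\alpha(X',Y)+(z'-z)\cdot(\tau'-\tau)\le-\tfrac14\,Q(X',Y).
\]

For the second term, fix $(u,k)$ and view $\sigma,\sigma'$ as vectors indexed by $E(u)$. By Cauchy--Schwarz and~\ref{r4},
\[
(g'-g)^2\le\frac{\|\sigma'-\sigma\|_2^2}{2k^3}\cdot\frac{\|\sigma'+\sigma\|_2^2}{2k^3}\le\frac{\|\sigma'-\sigma\|_2^2}{2k^3}\cdot2(g+g')\le2^{14}\,\frac{\|\sigma'-\sigma\|_2^2}{2k^3}.
\]
By~\ref{r1}, the sum in~\eqref{eq:step} is therefore at most
\[
2^{14}\sum_{e,k}\frac{(z'_{e,k}-\alpha_{u,k}\sigma_{e,k})^2}{2\alpha_{u,k}}\le2^{14}\,Q(X',Y).
\]
As $2^{14}p\theta\le1/8$, the second term is at most $\frac\theta8Q(X',Y)$. Adding the two bounds proves the lemma.
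\end{proof}

\subsection{The Complete Algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Certify}}\label{alg:cert}
\DontPrintSemicolon
Initialize $X$ with $z=0$, and with $f_e=c_e$ if $\kappa_e<0$ and $f_e=0$ otherwise.\;
Initialize $Y$ with $\ell=0$, $w_e=|\kappa_e|+6n$, and $\tau_{e,k}=2k$. Set $\Gamma\gets N^5$.\;
\While{$\Gamma>N^{-40}$}{
$(X',Y')\gets\textsc{Respond}(X,Y)$.\;
\lIf{$Q(X',Y)\le\Gamma/2$}{$X\gets X'$ and $\Gamma\gets\Gamma/2$ \quad(\emph{primal step}).}
\lElse{$Y\gets(1-\theta)Y+\theta Y'$ \quad(\emph{dual step}).}
}
\Return the pseudoflow of $X$ and the labels of $Y$.\;
\end{algorithm}

A \emph{phase} of Algorithm~\ref{alg:cert} is a run of dual steps together with the primal step that ends it. There are at most $45\lambda$ phases. During the dual steps of a phase, $X$ and $\Gamma$ are fixed.

In the initial states $X_0,Y_0$, all shortfalls are zero. So $Y_0$ is regular and the scale terms vanish. The vertex terms sum to at most $h(n+m)N\le N^4$, and the edge terms sum to $6n\sum_er_e\le3N^4$. Hence $Q(X_0,Y_0)\le N^5$.

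The rest of the analysis uses only the following three properties. They follow from the bound just shown, Lemma~\ref{lem:progress}, and~\ref{r2}, and their constants leave room for rounding.
\begin{enumerate}[label=(S\arabic*)]
\item\label{s1} Initially and after each primal step, $Q(X,Y)\le\Gamma$.
\item\label{s2} A dual step from a regular state gives a dual state and lowers $\Phi_X$ by at least $\theta\Gamma/64$.
\item\label{s3} Such a step changes each $\tau_{e,k}$ by at most $50\eps\theta k$.
\end{enumerate}

\begin{lemma}\label{lem:invariant}
The state $Y$ is always regular, and each phase has at most $64/\theta$ dual steps.
\end{lemma}
\begin{proof}
We use induction on the dual steps. Consider the state $Y$ just after one of them, and assume that all earlier dual states were regular. By~\ref{s1} and Lemma~\ref{lem:lower}, $\Phi_X$ falls by at most $\Gamma$ within a phase. By~\ref{s2}, no phase so far has had more than $64/\theta$ dual steps, counting the present one. By~\ref{s3}, each target has moved in total by at most
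\[
45\lambda\cdot(64/\theta)\cdot50\eps\theta k<k .
\]
So $\tau_{e,k}\in[k,3k]$.

To bound the loads, consider $\Lambda+\sum\Psi(g_{u,k})=\Phi_X+z\cdot\tau$, which depends only on the dual state. Within a phase, $\Phi_X$ does not rise, and $z\cdot\tau$ rises by at most $4n\sum_er_e\le2N^4$. Since the start of the algorithm, the quantity has thus risen by at most $90\lambda N^4\le N^5$.

Let $f_0$ be the initial pseudoflow. By~\eqref{eq:identity}, $A(f_0)+\Lambda$ is nonnegative at every dual state, and at $Y_0$ it equals $Q(X_0,Y_0)\le N^5$. So $\Lambda$ has fallen by at most $N^5$. The penalties started at zero, so they now sum to at most $2N^5$. By~\eqref{eq:a} this is less than $\Psi(2)$, and every load is below $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
By Lemma~\ref{lem:invariant}, Algorithm~\ref{alg:cert} makes $O(\lambda/\theta)=O(\log^2N)$ calls to \textsc{Respond}, each on a regular state. Each call takes $O(nh\log^2n\log N)$ time, which dominates the rest of its iteration. The algorithm stops just after a primal step, so $Q(X,Y)\le N^{-40}$ by~\ref{s1}. By Lemma~\ref{lem:small}, the output is $N^{-6}$-certified.
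\end{proof}

\appendix

\section{Push-Relabel with Dynamic Trees}\label{app:trees}

We implement Algorithm~\ref{alg:pr} as in~\cite{GT88}. Link-cut trees~\cite{ST83} maintain a rooted forest with values on its arcs. In $O(\log n)$ amortized time, they link a root to a vertex of another tree, cut an arc, or find the root of a vertex. In the same time, they find the minimum value on the path from a vertex to its root, or add a number to all values on that path.

Our forest consists of admissible arcs directed toward the roots, and the values are their rooms. The flow on a forest arc is recovered from its room when the arc is cut, or at the end. We keep a list of active vertices. Each vertex keeps a list of its admissible out-arcs, and a list of its incident edges sorted by $\Delta_e$. Since the $\Delta_e$ are powers of two, the edges whose $\hat d_e$ changes in a relabel form a prefix of the second list.

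In each iteration, we take an active vertex and find its root $v$.
\begin{itemize}
\item If $v$ is absorbing, we push along the tree path.
\item Otherwise, if $v$ has an admissible arc $v\to v'$, we find the root of $v'$. If that root is $v$, we push around the resulting cycle. If not, we link $v$ to $v'$.
\item Otherwise, we relabel $v$. For each edge whose $\hat d_e$ changes, we cut its arc if it is in the forest, and we recompute its quota and admissibility.
\end{itemize}
After a push, we find the arcs of zero room by repeated minimum queries and remove them from the forest and the lists. Only non-absorbing vertices receive a parent, and only roots are relabeled. So absorbing vertices are always roots, and the procedure executes Algorithm~\ref{alg:pr}.

An arc is cut only when its room reaches zero or its $\hat d_e$ changes. This happens $O(\sum_eh/\Delta_e)$ times. The number of links exceeds the number of cuts by less than $n$. With the counts of pushes and relabels in Section~\ref{sec:pr}, this gives the running time in Theorem~\ref{thm:pr}.

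\section{Capacity Scaling}\label{app:scaling}

The following is the standard scaling argument~\cite{EK72,AMO93}, in base $n$.

\begin{lemma}\label{lem:scaling}
Let $q=O(\log(nU)/\log n)$ be the number of base-$n$ digits of $U$. With $O(qn^2)$ additional time,
\begin{enumerate}[(a)]
\item maximum flow reduces to $q$ maximum flow problems, and
\item minimum-cost flow reduces to one call to Theorem~\ref{thm:main} and to finding integral optimal solutions of $q$ feasible minimum-cost flow problems with the original costs,
\end{enumerate}
where each of the $q$ problems is on a simple $n$-vertex graph with capacities at most $2n^3$.
\end{lemma}
\begin{proof}
(a) Let $c^{(j)}=\lfloor c/n^j\rfloor$, so $c^{(q)}=0$. Let $f$ be an integral maximum flow for $c^{(j+1)}$. Then $nf$ is feasible for $c^{(j)}$, and a minimum cut for $c^{(j+1)}$ has residual capacity at most $mn\le n^3$. It thus suffices to find a maximum flow in the residual graph after merging parallel arcs and truncating capacities at $n^3$.

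(b) Reject if $b(V)\ne0$ or $\|b\|_\infty>nU$. Otherwise, one maximum flow computation finds an integral feasible flow $f_0$ or shows that none exists. It remains to find a minimum-cost circulation $\varphi$ with $-f_0\le\varphi\le c-f_0$. At level $j$ we use the bounds
\[
-\lfloor f_0/n^j\rfloor\le\varphi\le\lfloor(c-f_0)/n^j\rfloor .
\]
At level $q$ the only solution is $0$. If $\varphi$ is optimal at level $j+1$, then $n\varphi$ is optimal for $n$ times the bounds of that level. Call these the old bounds. The bounds of level $j$ are wider by less than $n$ on each side.

Take an optimum $\varphi^*$ at level $j$ that minimizes $\|\varphi^*-n\varphi\|_1$, and decompose $\varphi^*-n\varphi$ into cycles that agree with it in sign. Each cycle has negative cost, since otherwise we could remove it from $\varphi^*$. By the optimality of $n\varphi$, each cycle uses an edge on which $n\varphi$ is at an old bound, in the direction that crosses that bound. On such an edge, $|\varphi_e^*-n\varphi_e|<n$. So the cycles carry at most $mn\le n^3$ in total.

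We may therefore restrict each edge to within $n^3$ of $n\varphi_e$. Subtracting the lower bounds and deleting edges of capacity zero gives a feasible instance with capacities at most $2n^3$.
\end{proof}

\section{Numerical Precision}\label{app:precision}

Let $\delta=N^{-50}$. We make three changes to Algorithm~\ref{alg:cert}.
\begin{enumerate}
\item We compute each term of $Q(X',Y)$ exactly, round it up to a multiple of $\delta$, and add the results. We take a primal step if this sum is at most $\Gamma/3$.
\item After a primal step, we round each $z_{e,k}$ down to a multiple of $\delta$.
\item After a dual step, we round the labels and targets down to multiples of $\delta$, and we replace each weight $w_e$ by $\delta\lceil w_e/\delta\rceil+\delta$.
\end{enumerate}
We check~\ref{s1}--\ref{s3}, using $\Gamma\ge N^{-40}$ and $\theta,\eps\ge N^{-3}$.

Rounding $z$ down gives a primal state. By~\eqref{eq:split}, it raises the gap by at most $\delta\sum_{e,k}\tau_{e,k}\le6N^4\delta\le\Gamma/6$. The gap after a primal step is thus at most half the old value of $\Gamma$, which is~\ref{s1}.

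The gap has at most $3N^3$ terms, so a dual step is taken only if $Q(X',Y)\ge\Gamma/4$. By Lemma~\ref{lem:progress}, the exact step lowers $\Phi_X$ by at least $\theta\Gamma/32$. Rounding changes each drop by less than $\delta$, so $w_e\ge|d_e|$ still holds. It increases no shortfall, and hence no penalty. It raises $\Lambda-z\cdot\tau$ by at most $4N^3\delta\le\theta\Gamma/64$. This proves~\ref{s2}. Property~\ref{s3} follows from~\ref{r2} and $\delta\le\eps\theta k$.

It remains to bound the sizes of the numbers. Each $w'_e$ is at most $\max\{w_e,\,|\kappa_e|+2h+6n\}$, so the weights never exceed $|\kappa_e|+2h+6n$. The stored values of $z,\ell,w,\tau$ are therefore dyadic rationals of $O(1)$ words. So are the loads, the multipliers, and the values of $F_e$ at multiples of $\Delta_e$ in $[-h,h]$. Push-relabel only adds, subtracts, and compares these values and the supplies, so $f'$ has the same form. The procedure \textsc{Respond} does not read the old pseudoflow, so denominators do not accumulate between calls.

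On each linear piece, $Z$ has dyadic coefficients of $O(1)$ words. Hence $\omega$, the entries of $X'$ and $Y'$, and the terms of the gap are ratios of $O(1)$-word integers. Every arithmetic operation in Section~\ref{sec:build} thus takes constant time.

\end{document}
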